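\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}

\title[Non-equilibrium fluctuations in arbitrary dimension]{Non-equilibrium fluctuations for Ginzburg--Landau dynamics in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{non-equilibrium fluctuations, Ginzburg--Landau model, gradient interface model, strictly stationary solutions, monotone operators, homogenization}
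\subjclass[2020]{60K35, 60F17; 60H15, 82C22, 35B27}

\begin{document}

\begin{abstract}
We prove the non-equilibrium central limit theorem for the conservative Ginzburg--Landau model and for the $\nabla\phi$ interface model in every dimension, for $C^2$ potentials whose second derivative lies between two positive constants. For the conservative model this extends the one-dimensional theorem of Chang and Yau. The fields are centered at their expectation. For the conservative model with smooth local Gibbs data they may be centered at the hydrodynamic solution if $d\le3$, and this restriction is sharp. The proof is based on subtracting strictly stationary solutions of the nonlinear dynamics driven by the same noise. It also applies to vector-valued and non-reversible systems with strongly monotone flux, and yields the Gaussian scaling limit of their steady states in an external field.
\end{abstract}

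\maketitle

\section{Introduction}

We consider the large scale fluctuations of interacting diffusions of the form
\begin{equation}\label{eq:main}
 d\eta^N_t=-D_ND_N^*\big(A(\eta^N_t)-b^N\big)dt+\sqrt2\,D_N\,dB^N_t
\end{equation}
on a $d$-dimensional periodic lattice of mesh $1/N$. Here $B^N$ is a family of independent Brownian motions, $A$ is a strongly monotone map, $b^N$ is an external field, and $D_N$ is the discrete divergence or the discrete gradient. If $A$ is the derivative of a convex potential, the first choice gives the conservative Ginzburg--Landau model and the second gives the $\nabla\phi$ interface model.

The law of large numbers for these two models is classical (cf.\ \cite{Fr,GPV,FS}): $\eta^N$ converges weakly to the solution of a nonlinear equation $\partial_t\rho=-DD^*(\Phi(\rho)-b)$. Fluctuating hydrodynamics predicts that $N^{d/2}(\eta^N-\E\eta^N)$ converges to the solution of
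\begin{equation}\label{eq:OU}
 dY_t=-DD^*\big(\Phi'(\rho_t)Y_t\big)dt+\sqrt2\,D\,dW_t,
\end{equation}
where $W$ is a cylindrical Wiener process. We prove this in every dimension.

In equilibrium, where $\rho$ is constant, such results are well understood (cf.\ \cite{Zh,GOS} and \cite[Chapter 11]{KL}). Their extension to non-constant profiles is a long-standing problem in the theory of hydrodynamic limits (cf.\ the discussions in \cite{KL,JM}). Chang and Yau \cite{CY} solved it for the conservative Ginzburg--Landau model with uniformly convex potential in dimension one. For symmetric simple exclusion, whose correlation functions satisfy closed linear equations, all dimensions are covered by \cite{Ra}. Jara and Menezes \cite{JM} treated a weakly asymmetric exclusion process in dimensions $d\le3$ by a sharp estimate on the relative entropy with respect to product measures. That estimate is of order $N^{d-2}$ for $d\ge3$ and has to be $o(N^{d/2})$, which excludes $d\ge4$. To our knowledge, \eqref{eq:OU} has not been derived out of equilibrium for either of the two anharmonic models above in any dimension $d\ge2$.

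Our starting point is an idea of Gess \cite{Ge}. In order to construct random attractors for quasilinear SPDE with rough noise, he subtracts from the solution a strictly stationary solution of a \emph{nonlinear}, strongly monotone equation with the same noise. The difference is then analyzed path by path, using the energy estimate and a compact embedding. The noise in \eqref{eq:main} is rough as well, since $D_NB^N$ is of order $N$. Subtracting a linear Ornstein--Uhlenbeck process would leave oscillations of order one. Instead we subtract, for every constant $p$, the strictly stationary solution $\zeta^{p,N}$ of \eqref{eq:main} with $b^N=0$ and spatial mean $p$. The energy identity for the difference shows that weak limits of $|\eta^N-\zeta^{p,N}|^2$ are bounded by $C|\rho-p|^2$.

We then use the same difference as a test function for the adjoint of the linearized dynamics. The error made in doing so is the Taylor remainder of $A$ between $\eta^N$ and $\zeta^{p,N}$, and it contributes $o(|\rho-p|)$ in the limit. Letting $p$ tend to $\rho(t,x)$ identifies the effective coefficient of the linearized dynamics as $\Phi'(\rho(t,x))$. Hence the derivative of the fluctuation field with respect to the noise and the initial data has a deterministic limit. By the Poincar\'e inequality the field is asymptotically linear in these data, and \eqref{eq:OU} follows. No rate of convergence is needed at any point, which is why the dimension plays no role.

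Several ingredients have appeared before. Coupling through the noise is used for the $\nabla\phi$ model in \cite{FS}. Solutions with constant tilt serve as correctors for the hydrodynamic limit in \cite{CDS,AD}, and the $C^2$ regularity of the surface tension is proved in \cite{AW,AD}. The linearized equation is used for the law of large numbers in \cite{Fr}. Gaussian limits in equilibrium were deduced from homogenization in \cite{NS,GOS}. For elliptic equations in random media, linearization and homogenization are shown to commute in \cite{AFK}, and the Poincar\'e inequality is applied to the error of a fluctuation expansion in \cite{DGO}. Oscillating test functions are due to Murat and Tartar \cite{MT}. Our estimate on the centering adapts the entropy method of \cite{Ya,JM}.

Section \ref{sec:frame} introduces the function spaces and the limit process. The assumptions and results are stated in Section \ref{sec:main} and applied to concrete models in Section \ref{sec:ex}. Section \ref{sec:proofs} contains the proofs.

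\section{Lattice Fields and Ornstein--Uhlenbeck Processes}\label{sec:frame}

Let $\T=\R^d/\Z^d$ and $\T_N=(N^{-1}\Z/\Z)^d$, $N\ge2$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2(\T)$, and $\bar f=\int_\T f$. A lattice field, i.e.\ a function on $\T_N$, is identified with the function on $\T$ that is constant on the cubes of side $1/N$ centered at the lattice points. The orthogonal projection onto lattice fields is denoted by $S_N$. The difference quotients
\[
 \partial^N_if(x)=N\big(f(x+e_i/N)-f(x)\big)
\]
act on all of $L^2(\T)$ and commute with $S_N$. We set $\nabla_N=(\partial_i^N)_{i\le d}$ and $\Delta_N=-\nabla_N^*\nabla_N$.

The operator $D_N$ maps $\R^m$-valued to $\R^k$-valued fields and is one of the following.
\begin{enumerate}
 \item[(C)] (Conservative case) $m=d$, $k=1$ and $D_Nu=\sum_i\partial_i^Nu_i$.
 \item[(I)] (Interface case) $m\ge1$, $k=md$ and $D_Nu=\nabla_Nu$.
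\end{enumerate}
Let $H_N$ be the image of the lattice fields under $D_N^*$, and $\Pi_N$ the orthogonal projection onto $H_N$. In both cases the elements of $H_N$ have mean zero and $D_N^*D_N=-\Delta_N$ on $H_N$. Hence
\begin{equation}\label{eq:coerc}
 \|u\|\le\|\nabla_Nu\|=\|D_Nu\|,\qquad u\in H_N.
\end{equation}
The state space of \eqref{eq:main} is $E_N=\R^k\oplus D_NH_N$. It consists of all scalar lattice fields in case (C) and of all tilted gradient fields in case (I). Each $\eta\in E_N$ has a unique representation $\eta=\bar\eta+D_Nu$ with $u\in H_N$, and we set
\[
 \|\eta\|_{-1}^2=|\bar\eta|^2+\|u\|^2\le\|\eta\|^2.
\]

In the continuum, $D$ denotes the divergence or the gradient, respectively. Let $H$ be the closure of $D^*C^\infty(\T;\R^k)$ in $L^2$, let $V=H\cap H^1(\T)$, and let $E=\R^k\oplus DV$. Then $V\subseteq H\subseteq V^*$ is a Gelfand triple and \eqref{eq:coerc} holds on $V$ for $\nabla$ and $D$. Weak $L^2$-limits of elements of $H_N$ belong to $H$. Evolution equations in $H$ are understood in the variational sense, in the class $L^2(0,T;V)\cap C([0,T];H)$. For strongly monotone Lipschitz operators from $V$ to $V^*$ they are uniquely solvable (cf.\ \cite{Li}).

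Let $\mathsf a:\R_+\times\T\to\R^{k\times k}$ be measurable, bounded and uniformly elliptic. Given $T\ge0$ and $f\in C^\infty(\T;\R^k)$, let $h$ solve
\begin{equation}\label{eq:h}
 \partial_th=D^*\sigma,\qquad\sigma=\mathsf a^{\top}Dh,\qquad h_T=D^*f
\end{equation}
on $[0,T]$, and put
\begin{equation}\label{eq:g}
 g_t=g_t^{T,f}=\bar f-\int_t^T\bar\sigma_s\,ds+D(-\Delta)^{-1}h_t\in H^1(\T;\R^k).
\end{equation}
Then $D^*g=h$. In case (C) this is the solution of $\partial_tg+\mathsf a\Delta g=0$ with $g_T=f$.

\begin{definition}\label{def:OU}
Let $Y_0:H^1(\T;\R^k)\to L^2(\Omega)$ be linear and bounded, and let $W$ be an independent cylindrical Wiener process on $L^2(\T;\R^m)$. The Ornstein--Uhlenbeck process with coefficient $\mathsf a$ and initial value $Y_0$ is
\[
 Y_T(f)=Y_0(g_0^{T,f})+\sqrt2\int_0^T\la D^*g_t^{T,f},dW_t\ra .
\]
\end{definition}

For $\mathsf a=\Phi'(\rho)$ this is the mild form of \eqref{eq:OU}.

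\section{Setup and Main Results}\label{sec:main}

Let $B^N(x)$, $x\in\T_N$, be independent two-sided standard Brownian motions in $\R^m$, with Wiener shifts $\theta_t$. Let $\eta_0^N$ be an $E_N$-valued random variable independent of $B^N$. Fix $b\in L^2(\T;\R^k)$ and set $b^N=S_Nb$. The spatial mean is conserved by \eqref{eq:main}. Writing $\eta^N_t=\bar\eta_0^N+D_Nu_t^N$, the equation becomes
\begin{equation}\label{eq:u}
 du^N_t=-D_N^*\big(A(\bar\eta_0^N+D_Nu_t^N)-b^N\big)dt+\sqrt2\,\Pi_NdB_t^N\quad\text{in }H_N.
\end{equation}
For $0<\lambda\le\Lambda$ let $\mathcal M$ be the set of $k\times k$ matrices $a$ with $q\cdot aq\ge\lambda|q|^2$ and $|aq|\le\Lambda|q|$ for all $q\in\R^k$. We assume:
\begin{enumerate}
 \item[(A1)] (Strong monotonicity) $A\in C^1(\R^k;\R^k)$ and $A'$ takes values in $\mathcal M$.
 \item[(A2)] (Initial profile) $\sup_N\E\|\eta_0^N\|^2<\infty$, and there is a deterministic $\rho_0\in E$ such that $\la\eta^N_0,f\ra\to\la\rho_0,f\ra$ in probability for all smooth $f$.
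 \item[(A3)] (Poincar\'e inequality) There is a constant $C$ such that
 \[
  \Var F(\eta_0^N)\le CN^{-d}\,\E\|F'(\eta_0^N)\|_*^2
 \]
 for all $N$ and all Lipschitz $F\in C^1(E_N)$, where $\|\cdot\|_*$ is the norm dual to $\|\cdot\|_{-1}$.
\end{enumerate}

\begin{remark}\label{rmk:init}
The matrix $A'$ need not be symmetric. Assumption (A3) is trivial for deterministic initial data. Since $\|\cdot\|_{-1}\le\|\cdot\|$, it follows from a Poincar\'e inequality, uniform in $N$, for the Euclidean norm $(\sum_x|\eta(x)|^2)^{1/2}$. By \cite{BL} it therefore holds for uniformly log-concave laws, and in particular for local Gibbs measures.
\end{remark}

Constants $C$ may vary between occurrences but never depend on $N$.

\subsection{Strictly stationary solutions}

We call a solution $(\eta_t)_{t\in\R}$ strictly stationary if it is a function of $B^N$ and $\eta_t=\eta_0\circ\theta_t$ almost surely for each $t$. This is the crude form of the notion used in \cite{Ge}, and it suffices here.

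\begin{theorem}[Strictly stationary solutions]\label{thm:stat}
Assume (A1). For each $p\in\R^k$, the solution of \eqref{eq:main} started from the constant field $p$ at time $s$ converges in mean square, as $s\to-\infty$, to a strictly stationary solution. Its law is the unique invariant measure on $p+D_NH_N$.

For $b=0$ denote this solution by $\zeta^{p,N}=p+D_Nz^{p,N}$. Then:
\begin{enumerate}
 \item[(i)] $\E\|\zeta_t^{p,N}-p\|^2\le C$ and $\E\|z_t^{p,N}\|^2\le CN^{-2/3}$.
 \item[(ii)] $\Phi_N(p):=\E A(\zeta_t^{p,N}(x))$ does not depend on $(t,x)$ and converges to a limit $\Phi(p)$. For $\vp\in L^2((0,T)\times\T;\R^k)$,
 \[
  \int_0^T\la A(\zeta_t^{p,N})-\Phi(p),\vp_t\ra\,dt\to0\quad\text{in }L^2(\Omega).
 \]
 \item[(iii)] $\Phi\in C^1(\R^k;\R^k)$, $|\Phi'|\le C$ and $q\cdot\Phi'(p)q\ge\lambda|q|^2$.
\end{enumerate}
\end{theorem}

For the two classical models these facts are essentially known (cf.\ \cite{GPV,FS,AW,AD}). We include a proof that does not use reversibility in case (I).

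\subsection{Non-equilibrium fluctuations}

Write $\rho_0=\bar\rho_0+Du_0$ with $u_0\in V$. The hydrodynamic solution is $\rho_t=\bar\rho_0+Du_t$, where
\begin{equation}\label{eq:hydro}
 \partial_tu=-D^*\big(\Phi(\bar\rho_0+Du)-b\big).
\end{equation}
From now on $h$, $\sigma$ and $g$ are given by \eqref{eq:h} and \eqref{eq:g} with $\mathsf a=\Phi'(\rho)$. We set
\[
 Y_t^N(f)=N^{d/2}\la\eta_t^N-\E\eta_t^N,f\ra,\qquad W^N=N^{d/2}B^N .
\]

\begin{theorem}[Non-equilibrium fluctuations]\label{thm:clt}
Let $d\ge1$ and assume (A1)--(A3). Let $T>0$.
\begin{enumerate}
 \item[(i)] For every smooth $f$ we have $\la\eta_T^N,f\ra\to\la\rho_T,f\ra$ in probability, and
 \[
  \E\Big|Y_T^N(f)-Y_0^N(g_0^{T,f})-\sqrt2\int_0^T\la D^*g_t^{T,f},dW_t^N\ra\Big|^2\to0 .
 \]
 \item[(ii)] Suppose that the finite-dimensional distributions of $(Y_0^N(f))_{f\in C^\infty}$ converge to those of a field $Y_0$. Then, for $\beta>2+d/2$, $Y^N$ converges in law in $C([0,T];H^{-\beta}(\T))$ to the Ornstein--Uhlenbeck process with coefficient $\Phi'(\rho)$ and initial value $Y_0$.
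\end{enumerate}
\end{theorem}

\subsection{Steady states}

Fix $p\in\R^k$. By strong monotonicity there is a unique $\rho_*\in p+DV$ with $D^*(\Phi(\rho_*)-b)=0$. Let $\mathcal L=D^*\Phi'(\rho_*)^\top D$, regarded as an operator in $H$.

\begin{theorem}\label{thm:steady}
Assume (A1), and let $\eta_0^N$ be distributed according to the invariant measure of \eqref{eq:main} on $p+D_NH_N$. Then (A2) and (A3) hold with $\rho_0=\rho_*$. For smooth $f$, $Y_0^N(f)$ converges in law to a centered Gaussian variable with variance
\[
 2\int_0^\infty\|e^{-t\mathcal L}D^*f\|^2dt .
\]
If $A$ is a gradient, this equals $\la D^*f,\mathcal L^{-1}D^*f\ra$.
\end{theorem}

\subsection{Centering at the hydrodynamic solution}

In case (C) we have $A=U'$ with $\lambda\le U''\le\Lambda$. Let $\mathsf n_s$ be the probability measure on $\R$ proportional to $e^{sy-U(y)}dy$, and let $\mathsf m(s)$ be its mean. The variance $\mathsf m'(s)$ lies in $[1/\Lambda,1/\lambda]$ by the Cram\'er--Rao and Brascamp--Lieb inequalities. Thus $\mathsf m$ is a smooth diffeomorphism of $\R$, and we will see that $\Phi=\mathsf m^{-1}$. The local Gibbs measure with continuous profile $\rho$ is
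\[
 \nu_\rho=\bigotimes_{x\in\T_N}\mathsf n_{\Phi(\rho(x))}.
\]
Let $\kappa_N=1$ for $d=1$, $\kappa_N=\log N$ for $d=2$, and $\kappa_N=N^{d-2}$ for $d\ge3$.

\begin{theorem}\label{thm:center}
In case (C) assume (A1) and $b=0$. Let $\rho_0\in C^\infty(\T)$ and let $\eta^N_0$ have law $\nu_{\rho_0}$. Then
\[
 \sup_{t\le T}\big|\la\E\eta_t^N-\rho_t,f\ra\big|\le CN^{-d}\kappa_N\|f\|_{C^5}.
\]
Consequently, for $d\le3$ and $\beta$ large enough, Theorem \ref{thm:clt} remains true with $N^{d/2}(\eta^N-\rho)$ in place of $Y^N$.
\end{theorem}

\begin{remark}
The restriction $d\le3$ cannot be removed. For $U(y)=y^2/2$ and $\rho_0(x)=\cos 2\pi x_1$, the mean $\E\eta^N_t$ decays at rate $4N^2\sin^2(\pi/N)$ and $\rho_t$ decays at rate $4\pi^2$. The resulting bias is of exact order $N^{-2}$, which is not $o(N^{-d/2})$ if $d\ge4$.
\end{remark}

\section{Examples}\label{sec:ex}

\subsection{The conservative Ginzburg--Landau model}

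Let $U\in C^2(\R)$ with $\lambda\le U''\le\Lambda$, and consider
\[
 d\eta_t^N=\Delta_NU'(\eta_t^N)\,dt+\sqrt2\sum_{i=1}^d\partial_i^NdB_{i,t}^N .
\]

\begin{example}
Let $\eta_0^N$ have law $\nu_{\rho_0}$ with $\rho_0$ continuous. In every dimension $Y^N$ converges to the solution of
\[
 dY=\Delta(\Phi'(\rho)Y)\,dt+\sqrt2\operatorname{div}dW,\qquad\partial_t\rho=\Delta\Phi(\rho),
\]
where $Y_0$ is Gaussian with $\E Y_0(f)^2=\int f^2/\Phi'(\rho_0)$. If $d\le3$ and $\rho_0$ is smooth, then $N^{d/2}(\eta^N-\rho)$ has the same limit.
\end{example}

Here (A3) holds by Remark \ref{rmk:init}. Assumption (A2) and the convergence of $Y^N_0$ follow from the limit theorems for independent variables.

\begin{remark}
The case $d=1$ is due to Chang and Yau \cite{CY}. Besides removing the restriction on the dimension, Theorem \ref{thm:clt} admits all deterministic initial configurations satisfying (A2). These have infinite entropy with respect to every local Gibbs measure.
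\end{remark}

\subsection{The $\nabla\phi$ interface model}

In case (I) let $m=1$ and $A=\nabla U$, where $U\in C^2(\R^d)$ and $\lambda\le\nabla^2U\le\Lambda$. The usual model has $U(y)=\sum_iU_0(y_i)$. Then $u^N$ is the rescaled height function, with its tilt and mean removed, and $\Phi$ is the gradient of the surface tension $\Sigma$.

\begin{example}
Let $\eta_0^N$ be deterministic and satisfy (A2). In every dimension $Y^N$ converges to $\nabla X$, where
\[
 dX=\operatorname{div}\big(\nabla^2\Sigma(\rho)\nabla X\big)dt+\sqrt2\,dW,\qquad X_0=0 .
\]
Under the Gibbs measure on $p+D_NH_N$ with Hamiltonian $\sum_x[U(\eta(x))-b^N(x)\cdot\eta(x)]$, the field $Y_0^N$ converges to the gradient of the Gaussian field with covariance $(-\operatorname{div}\nabla^2\Sigma(\rho_*)\nabla)^{-1}$.
\end{example}

\begin{remark}
For constant tilt, the static limit is proved in \cite{NS}, the dynamic limit in equilibrium in \cite{GOS}, and the static limit in planar domains in \cite{Mi}. Here the macroscopic tilt may vary. Every $\rho_*\in E$ occurs, as one sees by taking $b=\Phi(\rho_*)$. For this model we do not estimate $\E\eta^N-\rho$ on the scale $N^{-d/2}$.
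\end{remark}

\subsection{Non-reversible systems}

In case (I) the heights may be vector-valued and $A$ need not be a gradient.

\begin{example}
Let $d=2$, $m=1$ and $A(y)=(y_1+\frac12\sin y_2,\,y_2)$. Then (A1) holds, so Theorems \ref{thm:clt} and \ref{thm:steady} apply. The drift is not a gradient, and no formula for the invariant measure is used.
\end{example}

\section{Proofs}\label{sec:proofs}

We write $Q=(0,T)\times\T$. The set $\mathcal M$ is convex and stable under transposition, and
\[
 A(y)-A(y')=a(y,y')(y-y'),\qquad a(y,y'):=\int_0^1A'\big(y'+s(y-y')\big)ds\in\mathcal M .
\]

\subsection{A priori bounds and compensated compactness}

\begin{lemma}[A priori bounds]\label{lem:apriori}
There are $r>2$ and $C$, depending only on $d,k,\lambda,\Lambda$, with the following property. Let $a,F,G$ be measurable time-dependent lattice fields, with $a$ taking values in $\mathcal M$. Let $v:[0,T]\to H_N$ solve
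\[
 \partial_tv=-D_N^*(aD_Nv+F)+\Pi_NG .
\]
\begin{enumerate}
 \item[(i)] We have
 \[
  \sup_t\|v_t\|^2+\|D_Nv\|_{L^2(Q)}^2\le C\big(\|v_0\|^2+\|F\|_{L^2(Q)}^2+\|G\|_{L^2(Q)}^2\big).
 \]
 If $F=G=0$, then $\|v_t\|\le e^{-\lambda(t-s)}\|v_s\|$ for $s\le t$.
 \item[(ii)] If $v_0=0$ and $G=0$, then $\|D_Nv\|_{L^r(Q)}\le C\|F\|_{L^r(Q)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), test the equation with $v$ and use \eqref{eq:coerc} and Young's inequality. Part (ii) is Meyers' estimate, which is proved in Appendix \ref{app}.
\end{proof}

We fix this $r$ and put $\delta=1-2/r$, so that $\frac1r+\frac\delta2=\frac12$. For each $\ve>0$ there is a $C_\ve$ such that
\begin{equation}\label{eq:mod}
 |A'(y)-A'(y')|\le\ve(1+|y|)^\delta+C_\ve|y-y'|^\delta,\qquad y,y'\in\R^k .
\end{equation}
Indeed, for large $|y|$ the first term exceeds $2\Lambda$. For the remaining $y$, use uniform continuity if $|y-y'|$ is small and the second term otherwise.

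By (A1), the solution of \eqref{eq:u} is a $C^1$ function of $\eta_0^N$ and of the path $B^N|_{[0,T]}$, with bounded derivative. Perturb $\eta_0^N$ in the direction $q+D_Nv_0\in E_N$ and $B^N$ in the direction $\int_0^\cdot\ell_s\,ds$. The derivative $v$ of $u^N$ in this direction solves
\begin{equation}\label{eq:lin}
 \partial_tv=-D_N^*\big(A'(\eta^N)(q+D_Nv)\big)+\sqrt2\,\Pi_N\ell .
\end{equation}
By Lemma \ref{lem:apriori}, with $C$ independent of $T$,
\begin{equation}\label{eq:lip}
 \sup_t\|v_t\|^2+\|q+D_Nv\|_{L^2(Q)}^2\le C\big(T|q|^2+\|v_0\|^2+\|\ell\|_{L^2(Q)}^2\big).
\end{equation}
For a functional $F$ of $(\eta_0^N,B^N)$, let $|\mathcal DF|$ be the supremum of its derivatives over all directions with $|q|^2+\|v_0\|^2+\|\ell\|^2_{L^2(Q)}\le1$.

\begin{lemma}\label{lem:poinc}
Assume (A3). Let $F$ be the sum of a $C^1$ functional with bounded derivative and a Wiener integral with deterministic integrand. Then
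\[
 \Var F\le CN^{-d}\,\E|\mathcal DF|^2 ,
\]
with $C$ independent of $T$. If $|\mathcal DF|\le K$, then $\E|F-\E F|^4\le CK^4N^{-2d}$. If $\eta_0^N$ is deterministic, only directions with $q=0$ and $v_0=0$ are needed.
\end{lemma}

\begin{proof}
The Gaussian Poincar\'e inequality bounds the variance of a Wiener functional by the expected squared Cameron--Martin norm of its gradient (cf.\ \cite{Bo}). The squared Cameron--Martin norm of $\int_0^\cdot\ell$ is $N^d\|\ell\|_{L^2(Q)}^2$. Together with (A3) and the tensorization of the variance this gives the first bound. The second follows by applying the first to smooth truncations of $(F-\E F)^2$.
\end{proof}

The next lemma is deterministic. It is a lattice form of the parabolic div-curl lemma.

\begin{lemma}[Compensated compactness]\label{lem:cc}
Let $v^N:[0,T]\to H_N$ satisfy $\partial_tv^N=-D_N^*J^N$, and suppose that
\[
 \sup_t\|v_t^N\|+\|D_Nv^N\|_{L^2(Q)}+\|J^N\|_{L^2(Q)}\le C .
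\]
Then, along a subsequence, $v^N\to v$ in $L^2(Q)$, $v_t^N\wto v_t$ for every $t\in[0,T]$, $D_Nv^N\wto Dv$ and $J^N\wto J$. The limit belongs to $L^2(0,T;V)\cap C([0,T];H)$ and satisfies $\partial_tv=-D^*J$. If $(\tilde v^N,\tilde J^N)$ is a second such convergent sequence, then
\[
 J^N\cdot D_N\tilde v^N+\tilde J^N\cdot D_Nv^N\to J\cdot D\tilde v+\tilde J\cdot Dv
\]
in the sense of distributions on $Q$.
\end{lemma}

\begin{proof}
By the equation, each Fourier coefficient of $v^N$ is $\frac12$-H\"older continuous in time, uniformly in $N$. Lattice fields satisfy $\|v(\cdot+y)-v\|^2\le C|y|\,\|\nabla_Nv\|^2$ for $|y|\le1$. By \eqref{eq:coerc}, the high Fourier modes of $v^N$ are thus uniformly small in $L^2(Q)$. The Arzel\`a--Ascoli theorem and weak compactness give the stated convergences. The limit lies in $L^2(0,T;V)$ and has its time derivative in $L^2(0,T;V^*)$, so it is continuous in $H$.

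For $\vp\in C_c^\infty(Q)$, integrating $\frac d{dt}\la\vp v^N,\tilde v^N\ra$ gives
\[
 \int_Q\big(J^N\cdot D_N(\vp\tilde v^N)+\tilde J^N\cdot D_N(\vp v^N)\big)=\int_Q\partial_t\vp\;v^N\cdot\tilde v^N .
\]
The limits satisfy the same identity with $D$ in place of $D_N$. Since
\[
 \partial_i^N(\vp v)=\vp\,\partial_i^Nv+(\partial_i^N\vp)\,v(\cdot+e_i/N),
\]
the difference $D_N(\vp v^N)-\vp D_Nv^N$ converges strongly in $L^2(Q)$ to $D(\vp v)-\vp Dv$. The same holds for $\tilde v^N$. Comparing the two identities proves the claim.
\end{proof}

\subsection{Strictly stationary solutions (Theorem \ref{thm:stat})}

\begin{proof}[Proof of Theorem \ref{thm:stat}]
The construction is that of \cite{Ge}. Let $u(t;s)$ solve \eqref{eq:u} with mean $p$ and $u(s;s)=0$. We have $D_N^*A(p)=0$ and $\dim H_N\le kN^d$. Hence It\^o's formula gives
\begin{equation}\label{eq:ito}
 \frac d{dt}\E\|u(t;s)\|^2\le-\lambda\,\E\|D_Nu(t;s)\|^2+C(1+\|b\|^2).
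\end{equation}
By \eqref{eq:coerc}, $\E\|u(t;s)\|^2\le C$. By Lemma \ref{lem:apriori}(i), any two solutions with the same mean and the same noise approach each other at rate $\lambda$. For $s'\le s\le t_0$ we obtain
\[
 \E\sup_{t\ge t_0}\|u(t;s)-u(t;s')\|^2\le Ce^{-2\lambda(t_0-s)}.
\]
The limit $z$ as $s\to-\infty$ solves \eqref{eq:u} and is strictly stationary. The contraction also gives uniqueness of the invariant measure. The estimate \eqref{eq:ito} holds for $z$, so stationarity yields
\begin{equation}\label{eq:stat-energy}
 \E\|D_Nz_t\|^2\le C .
\end{equation}
Apply Lemma \ref{lem:poinc} and \eqref{eq:lip}, with $q=0$ and $v_0=0$, to $u(\cdot;s)$, and let $s\to-\infty$. For Lipschitz $F\in C^1(H_N)$ and $\vp\in L^2(Q)$ this gives
\begin{equation}\label{eq:stat-var}
\begin{split}
 \Var F(z_t)&\le CN^{-d}\,\E\|F'(z_t)\|^2,\\
 \Var\int_QA(p+D_Nz)\cdot\vp&\le CN^{-d}\|\vp\|_{L^2(Q)}^2 .
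\end{split}
\end{equation}

From now on $b=0$, and we drop the index $N$ from $z^p$ and $\zeta^p$. The joint law of these processes is invariant under time shifts and lattice translations.

(i): The first bound is \eqref{eq:stat-energy}. The field $\E z_t^p$ is constant and has mean zero, so it vanishes. Expand $z_t^p$ in discrete Fourier modes. Use \eqref{eq:stat-var} for the frequencies $|n|\le K$ and \eqref{eq:stat-energy} for the others. Then
\[
 \E\|z_t^p\|^2\le C(K^dN^{-d}+K^{-2}),
\]
and we take $K=N^{1/3}$.

Before proving (ii) and (iii) we derive bounds on $\Phi_N$ that are uniform in $N$. Let $|\cdot|_s$ denote the norm of $L^s(\Omega\times\T)$. Let $e_t$ be the difference of the solutions of \eqref{eq:main} started at time $0$ from the constants $p$ and $p'$. Lemma \ref{lem:apriori}(ii) gives $\int_0^t|e_s|_r^r\,ds\le Ct|p-p'|^r$. As $s\to\infty$, $e_s$ converges in law to $\zeta_0^p-\zeta_0^{p'}$. By Fatou's lemma,
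\begin{equation}\label{eq:Lr}
 |\zeta_t^p-\zeta_t^{p'}|_r\le C|p-p'| .
\end{equation}
In particular, the maps $\Phi_N$ are uniformly Lipschitz. Since $\E\|z_t^p-z_t^{p'}\|^2$ is constant in time,
\[
 \E\la A(\zeta^p)-A(\zeta^{p'}),D_N(z^p-z^{p'})\ra=0 .
\]
Therefore
\begin{equation}\label{eq:PhiN-mon}
 (\Phi_N(p)-\Phi_N(p'))\cdot(p-p')=\E\la A(\zeta^p)-A(\zeta^{p'}),\zeta^p-\zeta^{p'}\ra\ge\lambda|p-p'|^2 .
\end{equation}
Next let $w=z^{p+q}-z^p-z^{p'+q}+z^{p'}$, $a=a(\zeta^{p+q},\zeta^p)$ and $a'=a(\zeta^{p'+q},\zeta^{p'})$. Then
\[
 \partial_tw=-D_N^*(aD_Nw+F),\qquad F=(a-a')(\zeta^{p'+q}-\zeta^{p'}).
\]
As before, stationarity gives $\E\la aD_Nw+F,D_Nw\ra=0$, and so $|aD_Nw+F|_2\le C|F|_2$. By H\"older's inequality and \eqref{eq:Lr}, $|F|_2\le C|q|\,|a-a'|_{2/\delta}$. Using \eqref{eq:mod}, \eqref{eq:stat-energy} and \eqref{eq:Lr} we arrive at
\begin{equation}\label{eq:second}
\begin{split}
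 &|\Phi_N(p+q)-\Phi_N(p)-\Phi_N(p'+q)+\Phi_N(p')|\\
 &\qquad\le C|q|\big(\ve(1+|p|+|q|)^\delta+C_\ve|p-p'|^\delta\big).
\end{split}
\end{equation}

(ii): In view of \eqref{eq:stat-var}, we only have to show that $\Phi_N(p)$ converges.

In case (C), \eqref{eq:u} is the Langevin equation for the energy $\sum_xU(p+D_Nu(x))$. Hence, for any $s$, the law of $\zeta_t^p$ is the product measure $\mathsf n_s^{\otimes\T_N}$ conditioned on $\bar\eta=p$. It follows that
\[
 s=\int U'\,d\mathsf n_s=\int\Phi_N(\bar\eta)\,d\mathsf n_s^{\otimes\T_N}(\eta).
\]
Under the product measure $\bar\eta\to\mathsf m(s)$ in mean square. Since the $\Phi_N$ are uniformly Lipschitz, $\Phi_N(\mathsf m(s))\to s$. Thus $\Phi=\mathsf m^{-1}$.

In case (I) we compare two lattices with $N\le M\le2N$. We have $\Pi_NB^N=B^N-\bar B^N$. Hence
\[
 \phi_t^N(x)=N\big(z^{p,N}_{t/N^2}(x/N)+\sqrt2\,\bar B^N_{t/N^2}\big),\qquad x\in\Z^d,
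\]
solves $d\phi^N=-\nabla^*A(p+\nabla\phi^N)dt+\sqrt2\,d\beta^N$. Here $\nabla$ is the gradient of the unit lattice and $\beta^N_t(x)=NB^N_{t/N^2}(x/N)$. By (i),
\[
 \E|\phi_t^N(x)|^2+\E|\phi_t^M(x)|^2\le CN^{4/3},\qquad0\le t\le N^2 .
\]
Couple the noises so that $\beta^N=\beta^M$ on the box $\{0,\dots,N-1\}^d$. On this box $w=\phi^N-\phi^M$ solves $\partial_tw=-\nabla^*(a\nabla w)$ with $a\in\mathcal M$. Choose $0\le\chi\le1$ supported in the box, with $|\nabla\chi|\le C/N$ and $\sum\chi^2\ge N^d/C$. Testing with $\chi^2w$ and using $|\nabla(\chi^2)|\le C(\chi/N+N^{-2})$, we get
\[
 \frac d{dt}\sum_x\chi^2|w|^2\le-\lambda\sum_x\chi^2|\nabla w|^2+CN^{-2}\sum_{|x|_\infty\le2N}|w|^2 .
\]
Thus $\int_0^{N^2}\sum_x\chi^2\,\E|\nabla w|^2dt\le CN^{d+4/3}$. For every $(t,x)$ we have
\[
 |\Phi_N(p)-\Phi_M(p)|^2\le\Lambda^2\,\E|\nabla w_t(x)|^2 .
\]
Hence $|\Phi_N(p)-\Phi_M(p)|\le CN^{-1/3}$. Summing over dyadic scales shows that $\Phi_N(p)$ is a Cauchy sequence.

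(iii): The limit $\Phi$ is Lipschitz and inherits \eqref{eq:second} and the lower bound in \eqref{eq:PhiN-mon}. Letting $q\to0$ in \eqref{eq:second} shows that its almost everywhere defined derivative is uniformly continuous on bounded sets. Hence $\Phi\in C^1$, and the bounds on $\Phi'$ follow.
\end{proof}

\subsection{Non-equilibrium fluctuations (Theorem \ref{thm:clt})}

Fix $T>0$ and a smooth $f$. For each realization, let $h^N:[0,T]\to H_N$ solve the backward equation
\begin{equation}\label{eq:hN}
 \partial_th^N=D_N^*\sigma^N,\qquad\sigma^N=A'(\eta^N)^\top D_Nh^N,\qquad h_T^N=D_N^*S_Nf .
\end{equation}
The process $h^N$ is not adapted, but it will never appear in a stochastic integral. Reverse time and apply Lemma \ref{lem:apriori} to $h^N-h_T^N$. Since $D_Nh_T^N$ is uniformly bounded, we obtain the deterministic bound
\begin{equation}\label{eq:h-bound}
 \sup_t\|h_t^N\|+\|D_Nh^N\|_{L^r(Q)}\le C .
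\end{equation}
The following proposition is the main step.

\begin{proposition}[Homogenization of the linearized dynamics]\label{prop:hom}
Assume (A1) and (A2). Then
\[
 X_N:=|\la\eta_T^N-\rho_T,f\ra|+\|h^N-h\|_{L^2(Q)}+\|h_0^N-h_0\|+\Big|\int_Q(\sigma^N-\sigma)\Big|
\]
converges to $0$ in probability.
\end{proposition}

\begin{proof}
\emph{Step 1: Reduction to one realization.} We realize all systems on one probability space. Suppose that $\PP(X_N>\gamma)\ge2\gamma$ along a subsequence, for some $\gamma>0$. Enumerate $\mathbb Q^k=\{p_1,p_2,\dots\}$ and set
\[
 \mathcal E_N=\|\eta_0^N\|^2+\sum_j2^{-j}\|\zeta^{p_j,N}-p_j\|_{L^2(Q)}^2 .
\]
By (A2) and Theorem \ref{thm:stat}(i), there is a $K$ with $\PP(\mathcal E_N>K)\le\gamma$ for all $N$. By (A2) and Theorem \ref{thm:stat}, along a further subsequence we have almost surely
\begin{gather*}
 \|z_0^{p,N}\|+\|z_T^{p,N}\|+\|z^{p,N}\|_{L^2(Q)}\to0,\\
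 \int_Q\big(A(\zeta^{p,N})-\Phi(p)\big)\cdot\vp\to0,\qquad\la\eta_0^N-\rho_0,\psi\ra\to0,
\end{gather*}
for all $p\in\mathbb Q^k$ and all $\vp,\psi$ in countable dense sets of smooth functions. With probability at least $\gamma$, the event $\{X_N>\gamma,\ \mathcal E_N\le K\}$ occurs for infinitely many $N$ in this subsequence.

We may therefore fix one realization and a sequence of $N$ along which $X_N>\gamma$, the convergences above hold, and
\[
 \eta_0^N\wto\rho_0,\qquad\zeta^{p,N}\wto p,\qquad A(\zeta^{p,N})\wto\Phi(p)
\]
weakly in $L^2(\T)$ and $L^2(Q)$, respectively, for all $p\in\mathbb Q^k$. In particular, $\bar\eta_0^N\to\bar\rho_0$ and $u_0^N\wto u_0$. We will show that $X_N\to0$ along a subsequence, which is a contradiction. Diagonal subsequences are taken without further mention.

\emph{Step 2: Subtracting the stationary solutions.} For $p\in\mathbb Q^k$ put
\[
 v^N=u^N-z^{p,N},\qquad e^N=\eta^N-\zeta^{p,N}=D_Nv^N+\bar\eta_0^N-p .
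\]
The noise cancels, and
\[
 \partial_tv^N=-D_N^*J^N,\qquad J^N=A(\eta^N)-A(\zeta^{p,N})-b^N=a(\eta^N,\zeta^{p,N})e^N-b^N .
\]
By Lemma \ref{lem:apriori}(i), $(v^N,J^N)$ satisfies the assumptions of Lemma \ref{lem:cc}. In particular, $\eta^N$ is bounded in $L^2(Q)$. Let $\varrho$ and $j$ be the weak limits of $\eta^N$ and $A(\eta^N)$.

Apply Lemma \ref{lem:cc} to two copies of $(v^N,J^N)$. Since $b^N$ and $\bar\eta_0^N$ converge strongly, for $0\le\vp\in C_c^\infty(Q)$ we obtain
\begin{equation}\label{eq:minty}
\begin{split}
 \lambda\limsup_N\int_Q\vp|e^N|^2&\le\lim_N\int_Q\vp\,\big(A(\eta^N)-A(\zeta^{p,N})\big)\cdot e^N\\
 &=\int_Q\vp\,(j-\Phi(p))\cdot(\varrho-p).
\end{split}
\end{equation}
Thus, at almost every point of $Q$, we have $(j-\Phi(p))\cdot(\varrho-p)\ge0$ for all rational $p$. By continuity this holds for all $p\in\R^k$. Taking $p=\varrho-sq$ with $q\in\R^k$ and $s\downarrow0$ gives $j=\Phi(\varrho)$.

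For $p=0$, the limit $v$ of $v^N$ satisfies $\varrho=\bar\rho_0+Dv$ and $v_0=u_0$. It solves \eqref{eq:hydro}, because $D^*\Phi(0)=0$. By uniqueness, $v=u$ and $\varrho=\rho$. Moreover, $u_T^N=v_T^N+z_T^{0,N}\wto u_T$, so the first term of $X_N$ tends to zero. Since $\Phi$ is Lipschitz, \eqref{eq:minty} now gives
\begin{equation}\label{eq:loceq}
 \limsup_N\int_Q\vp\,|\eta^N-\zeta^{p,N}|^2\le C\int_Q\vp\,|\rho-p|^2,\qquad p\in\mathbb Q^k .
\end{equation}

\emph{Step 3: Testing the backward equation with $v^N$.} By \eqref{eq:h-bound}, Lemma \ref{lem:cc} also applies to $(h^N,-\sigma^N)$. Denote the limit by $(\hat h,-\hat\sigma)$, and put $\xi^N=D_Nh^N$ and $\xi=D\hat h$. Pair this sequence with $(v^N,J^N)$, and use again that $b^N$ and $\bar\eta^N_0$ converge strongly. Then, in the sense of distributions,
\begin{align*}
 R^N&:=\xi^N\cdot\big(A(\eta^N)-A(\zeta^{p,N})\big)-\sigma^N\cdot e^N\\
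 &\;\longrightarrow\;R_p:=\xi\cdot(\Phi(\rho)-\Phi(p))-\hat\sigma\cdot(\rho-p).
\end{align*}
By the definition of $\sigma^N$, we have $R^N=\xi^N\cdot\big(a(\eta^N,\zeta^{p,N})-A'(\eta^N)\big)e^N$. Hence \eqref{eq:mod} yields
\[
 |R^N|\le|\xi^N|\,|e^N|\,\big(\ve(1+|\eta^N|)^\delta+C_\ve|e^N|^\delta\big).
\]
The functions $|\xi^N|^r+(1+|\eta^N|)^2$ are bounded in $L^1(Q)$. We may assume that they converge weakly to a finite measure $\mu$, which does not depend on $p$. Let $0\le\vp\in C_c^\infty(Q)$ and $M_p(\vp)=\int_Q\vp|\rho-p|^2$. H\"older's inequality with exponents $r,2,2/\delta$ and \eqref{eq:loceq} give
\[
 \Big|\int_Q\vp R_p\Big|\le C\mu(\vp)^{1/r}M_p(\vp)^{1/2}\Big(\ve\,\mu(\vp)^{\delta/2}+C_\ve M_p(\vp)^{\delta/2}\Big).
\]
Let $\vp$ run through a standard approximate identity centered at a point of $Q$. By Lebesgue's differentiation theorem, at almost every point $\mu(\vp)$ converges to the density $\Gamma<\infty$ of the absolutely continuous part of $\mu$. Therefore, outside one null set,
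\[
 \big|\xi\cdot(\Phi(\rho)-\Phi(p))-\hat\sigma\cdot(\rho-p)\big|\le C\,\Gamma^{1/r}|\rho-p|\big(\ve\,\Gamma^{\delta/2}+C_\ve|\rho-p|^\delta\big)
\]
for all rational $\ve>0$ and all rational $p$. By continuity this holds for all $p\in\R^k$. Take $p=\rho-sq$, divide by $s$, and let first $s\downarrow0$ and then $\ve\downarrow0$. We find $\xi\cdot\Phi'(\rho)q=\hat\sigma\cdot q$ for all $q$, that is,
\[
 \hat\sigma=\Phi'(\rho)^\top D\hat h .
\]
Since $h_T^N\to D^*f$, the function $\hat h$ solves \eqref{eq:h}. By uniqueness, $\hat h=h$ and $\hat\sigma=\sigma$. Thus the second and fourth terms of $X_N$ tend to zero.

\emph{Step 4: Strong convergence at time zero.} We know that $h_0^N\wto h_0$. The function $t\mapsto\|h_t^N\|$ is nondecreasing, so for $0<\tau\le T$
\[
 \limsup_N\|h_0^N\|^2\le\lim_N\frac1\tau\int_0^\tau\|h_t^N\|^2dt=\frac1\tau\int_0^\tau\|h_t\|^2dt .
\]
As $\tau\downarrow0$, the right hand side tends to $\|h_0\|^2$. Hence $h_0^N\to h_0$ strongly, and $X_N\to0$.
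\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
(i): The law of large numbers is contained in Proposition \ref{prop:hom}. Let $g=g^{T,f}$ and
\[
 F=\la\eta_T^N,f\ra-\la\eta_0^N,g_0\ra-\sqrt2\int_0^T\la h_t,dB_t^N\ra .
\]
We have to show that $N^d\Var F\to0$. If $v$ solves \eqref{eq:lin}, then \eqref{eq:hN} gives
\[
 \frac d{dt}\la v_t,h_t^N\ra=-q\cdot\bar\sigma_t^N+\sqrt2\,\la\ell_t,h_t^N\ra .
\]
We also have
\[
 \la\eta_T^N,f\ra=\bar\eta_0^N\cdot\bar f+\la u_T^N,h_T^N\ra,\qquad
 \la\eta_0^N,g_0\ra=\bar\eta_0^N\cdot\Big(\bar f-\int_Q\sigma\Big)+\la u_0^N,D_N^*g_0\ra .
\]
Consequently, the derivative of $F$ in the direction $(q,v_0,\ell)$ equals
\[
 q\cdot\int_Q(\sigma-\sigma^N)+\la v_0,h_0^N-D_N^*g_0\ra+\sqrt2\int_0^T\la\ell_t,h_t^N-h_t\ra\,dt .
\]
Lemma \ref{lem:poinc} yields
\[
 N^d\Var F\le C\,\E\Big[\Big|\int_Q(\sigma^N-\sigma)\Big|^2+\|h_0^N-D_N^*g_0\|^2+\|h^N-h\|_{L^2(Q)}^2\Big].
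\]
Since $g_0\in H^1$, we have $D_N^*g_0\to D^*g_0=h_0$ in $L^2$. The expression in brackets tends to zero in probability by Proposition \ref{prop:hom}, and it is bounded by \eqref{eq:h-bound}. This proves (i).

(ii): By Lemma \ref{lem:poinc}, $\E|Y_0^N(\psi)|^4\le C\|\psi\|_{H^1}^4$. Hence $Y_0$ extends to a bounded map from $H^1$ to $L^2(\Omega)$, and the assumed convergence extends to test functions in $H^1$. The Wiener integrals in (i) are jointly Gaussian and independent of $Y_0^N$. Their covariances converge to those in Definition \ref{def:OU}, because $S_N$ converges strongly to the identity. So (i) gives the convergence of the finite-dimensional distributions.

It remains to prove tightness. For $0\le s\le t\le T$, the derivative of $\la\eta_t^N-\eta_s^N,\psi\ra$ in the direction $(q,v_0,\ell)$ is
\[
 \int_s^t\Big(-\la A'(\eta^N)(q+D_Nv),D_ND_N^*\psi\ra+\sqrt2\,\la\ell,D_N^*\psi\ra\Big)d\tau .
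\]
By \eqref{eq:lip}, for unit directions this is at most $C|t-s|^{1/2}\|\psi\|_{H^2}$. Lemma \ref{lem:poinc} gives
\[
 \E|Y_t^N(\psi)-Y_s^N(\psi)|^4\le C|t-s|^2\|\psi\|_{H^2}^4 .
\]
Choose $2+d/2<\beta'<\beta$ and sum over Fourier modes. Then
\[
 \E\|Y_0^N\|^4_{H^{-\beta'}}\le C,\qquad\E\|Y_t^N-Y_s^N\|_{H^{-\beta'}}^4\le C|t-s|^2 .
\]
Tightness follows from Kolmogorov's criterion and the compactness of the embedding $H^{-\beta'}\subseteq H^{-\beta}$.
\end{proof}

\subsection{Steady states (Theorem \ref{thm:steady})}

\begin{proof}[Proof of Theorem \ref{thm:steady}]
The moment bound in (A2) follows from \eqref{eq:stat-energy}, and (A3) follows from \eqref{eq:stat-var}. To identify the profile, let $\tilde\eta^N$ be the solution started from the constant $p$ with the same noise, and let $\tilde\rho$ be its hydrodynamic limit. By Lemma \ref{lem:apriori}(i) and its continuum analogue,
\[
 \E|\la\eta_T^N-\tilde\eta_T^N,f\ra|+|\la\tilde\rho_T-\rho_*,f\ra|\le Ce^{-\lambda T},
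\]
with $C$ independent of $T$. By Proposition \ref{prop:hom}, $\la\tilde\eta_T^N-\tilde\rho_T,f\ra\to0$ in probability. Since $\eta_T^N$ has the law of $\eta_0^N$ and $T$ is arbitrary, (A2) holds with $\rho_0=\rho_*$.

Now $\rho_t=\rho_*$ and $h_t=e^{-(T-t)\mathcal L}D^*f$. The mean $\bar\eta^N_0=p$ is deterministic, so \eqref{eq:stat-var} gives
\[
 \limsup_N\E|Y_0^N(g_0^{T,f})|^2\le C\|h_0\|^2\le Ce^{-2\lambda T}.
\]
By Theorem \ref{thm:clt}(i), $Y^N_T(f)$ is therefore asymptotically within $Ce^{-\lambda T}$ in $L^2(\Omega)$ of a centered Gaussian variable with variance $2\int_0^T\|e^{-t\mathcal L}D^*f\|^2dt$. It has the same law as $Y_0^N(f)$, and we let $T\to\infty$.

If $A=\nabla U$, then $z^{p,N}_t$ has density proportional to $\exp(-\sum_xU(p+D_Nu(x)))$ on $H_N$. Hence $\Phi_N$ is the gradient of
\[
 p\mapsto-N^{-d}\log\int_{H_N}\exp\Big(-\sum_xU(p+D_Nu(x))\Big)du .
\]
So $\Phi'$ is symmetric, $\mathcal L$ is self-adjoint, and $2\int_0^\infty e^{-2t\mathcal L}dt=\mathcal L^{-1}$.
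\end{proof}

\subsection{Centering at the hydrodynamic solution (Theorem \ref{thm:center})}

The function $\Phi=\mathsf m^{-1}$ is smooth and $\lambda\le\Phi'\le\Lambda$. By classical parabolic theory, the solution of $\partial_t\rho=\Delta\Phi(\rho)$ is smooth on $[0,T]\times\T$. In this subsection lattice sites are written as subscripts and the time variable is often suppressed. Put $s=\Phi(\rho)$ and
\[
 w_x=U'(\eta_x)-s_x,\qquad\Psi_x=w_x-\Phi'(\rho_x)(\eta_x-\rho_x).
\]
Let $F_t$ be the density of the law of $\eta_t^N$ with respect to $\nu_{\rho_t}$. Write $\partial_x=\partial/\partial\eta_x$ and $\partial=(\partial_x)_{x\in\T_N}$. The relative entropy and the Fisher information are
\[
 \mathcal H_t=\E\log F_t(\eta^N_t),\qquad\mathcal I_t=\E\sum_x\big|(D_N^*\partial\log F_t)_x\big|^2(\eta^N_t).
\]
Only derivatives tangent to the hyperplanes $\{\bar\eta=\text{const}\}$ enter $\mathcal I_t$.

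We will use the entropy inequality $\E X\le\gamma^{-1}(\mathcal H+\log\int e^{\gamma X}d\nu_\rho)$, $\gamma>0$, in two ways. Let $Z_x=Z_x(\eta_x)$ be centered and uniformly sub-Gaussian under $\nu_\rho$. Examples are $w_x$ and $\eta_x-\rho_x$. For deterministic $c_x$, and for symmetric matrices $0\le M\le C$, we have
\begin{equation}\label{eq:ent}
 \Big|\E\sum_xc_xZ_x\Big|\le\mathcal H+C\sum_xc_x^2,\qquad\E[Z\cdot MZ]\le C(\mathcal H+\operatorname{tr}M).
\end{equation}
The first bound follows from independence. For the second, let $\mathsf g$ be an independent standard Gaussian vector. For a small fixed $\gamma$,
\[
 \int e^{\gamma Z\cdot MZ}d\nu_\rho=\E_{\mathsf g}\int e^{\sqrt{2\gamma}\,Z\cdot M^{1/2}\mathsf g}d\nu_\rho\le\E_{\mathsf g}e^{C\gamma\,\mathsf g\cdot M\mathsf g}\le e^{C\operatorname{tr}M}.
\]
The next lemma is the analogue for diffusions of the main estimate of \cite{JM}.

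\begin{lemma}\label{lem:JM}
For deterministic $|c_x|\le K$ and $t\le T$,
\[
 \Big|\E\sum_xc_x\Psi_x\Big|\le\tfrac12\mathcal I_t+C_K(\mathcal H_t+\kappa_N).
\]
\end{lemma}

\begin{proof}
The adjoint of $\partial_x$ in $L^2(\nu_\rho)$ is $\partial_x^*=-\partial_x+w_x$. The function
\[
 \tau_x(y)=e^{U(y)-s_xy}\int_y^\infty(y'-\rho_x)e^{s_xy'-U(y')}dy'
\]
satisfies $\partial_x^*\tau_x=\eta_x-\rho_x$. It is bounded, uniformly in $x$ and $t$. For large $y$ this follows from $0\le y'-\rho_x\le C(U'(y')-s_x)$. For large $-y$ one replaces $\int_y^\infty$ by $-\int_{-\infty}^y$ and argues in the same way. Integration by parts gives $\int\tau_x\,d\mathsf n_{s_x}=\mathsf m'(s_x)=1/\Phi'(\rho_x)$.

Hence $Z_x=c_x(1-\Phi'(\rho_x)\tau_x(\eta_x))$ is bounded and centered under $\nu_\rho$, and $\partial_x^*Z_x=c_x\Psi_x$. Therefore
\[
 \sum_xc_x\Psi_x=\sum_x\partial_x^*(Z_x-\bar Z)+N^d\bar Z\bar w-N^{-d}\sum_x\partial_xZ_x .
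\]
The vector field $Z-\bar Z$ is tangent to the hyperplanes $\{\bar\eta=\text{const}\}$. Integrating by parts and using $D_ND_N^*=-\Delta_N$, we obtain
\begin{align*}
 \Big|\E\sum_x\partial_x^*(Z_x-\bar Z)\Big|&=\Big|\E\sum_x(Z_x-\bar Z)\,\partial_x\log F_t\Big|\\
 &\le\tfrac12\mathcal I_t+\tfrac12\E\big[Z\cdot(-\Delta_N)^{-1}Z\big],
\end{align*}
where $(-\Delta_N)^{-1}$ is set to zero on constants. This matrix has norm at most one, and its trace is at most $C\sum_{0<|n|_\infty\le N}|n|^{-2}\le C\kappa_N$.

Next, $|\partial_xZ_x|=|w_xZ_x-c_x\Psi_x|\le C(1+w_x^2)$. So the two remaining terms are bounded by
\[
 N^d\bar Z^2+N^d\bar w^2+C+CN^{-d}\sum_xw_x^2 .
\]
The three quadratic forms appearing here have bounded norm and bounded trace. The claim follows from \eqref{eq:ent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:center}]
Let $\mathcal G$ be the generator of \eqref{eq:main}, and let $\psi_t$ be the density of $\nu_{\rho_t}$ with respect to the reversible measure $\mathsf n_0^{\otimes\T_N}$. Yau's entropy inequality \cite{Ya} states that
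\[
 \mathcal H_t+\int_0^t\mathcal I_\tau\,d\tau\le\mathcal H_0+\int_0^t\E\big[\psi_\tau^{-1}(\mathcal G-\partial_\tau)\psi_\tau\big](\eta^N_\tau)\,d\tau .
\]
Here $\mathcal H_0=0$. Since $\partial_ts=\Phi'(\rho)\Delta s$, a direct computation gives
\begin{align*}
 \psi^{-1}(\mathcal G-\partial_t)\psi&=\sum_x(\Delta_Ns)_xw_x-\sum_x(\partial_ts)_x(\eta_x-\rho_x)\\
 &=\sum_x(\Delta s)_x\Psi_x+\sum_x(\Delta_Ns-\Delta s)_xw_x .
\end{align*}
We have $\Delta_Ns-\Delta s=O(N^{-2})$ and $N^{d-2}\le C\kappa_N$. Thus Lemma \ref{lem:JM}, \eqref{eq:ent} and Gronwall's inequality yield
\begin{equation}\label{eq:H-bound}
 \sup_{t\le T}\mathcal H_t+\int_0^T\mathcal I_t\,dt\le C\kappa_N .
\end{equation}

Let $\|f\|_{C^5}\le1$, $t_1\le T$ and $g=g^{t_1,f}$. Then $\partial_tg+\Phi'(\rho)\Delta g=0$, and Schauder theory gives $\sup_t\|g_t\|_{C^4}\le C$. We compute
\begin{align*}
 \frac d{dt}\E\sum_x(\eta_x-\rho_x)g_x={}&\E\sum_x(\Delta g)_x\Psi_x+\E\sum_x(\Delta_Ng-\Delta g)_xw_x\\
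 &+\sum_x(\Delta_Ns-\Delta s)_x\,g_x .
\end{align*}
The last sum is $O(N^{d-2})$, and $\E\eta_x=\rho_x$ at time $0$. By Lemma \ref{lem:JM}, \eqref{eq:ent} and \eqref{eq:H-bound}, at time $t_1$ we obtain
\[
 \Big|N^{-d}\,\E\sum_x(\eta_x-\rho_x)f_x\Big|\le CN^{-d}\kappa_N .
\]
The cubes are centered at the lattice points, so $(S_Nf)_x-f_x=O(N^{-2})$. By \eqref{eq:ent} and \eqref{eq:H-bound} we may thus replace $f_x$ by $(S_Nf)_x$. Finally,
\[
 N^{-d}\sum_x\eta_x(S_Nf)_x=\la\eta,f\ra,\qquad N^{-d}\sum_x\rho_x(S_Nf)_x=\la\rho,f\ra+O(N^{-2}).
\]
This proves the estimate. The last assertion follows since $N^{-d/2}\kappa_N\to0$ for $d\le3$.
\end{proof}

\appendix
\section{Meyers' estimate on the lattice}\label{app}

We prove Lemma \ref{lem:apriori}(ii) by the perturbation argument of \cite{Me}. Let $\alpha=\Lambda^2/\lambda$. For $a\in\mathcal M$, expanding the square gives
\[
 |q-aq/\alpha|\le\vartheta|q|,\qquad\vartheta=(1-\lambda^2/\Lambda^2)^{1/2}<1 .
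\]
Define $\mathcal KF=D_Nw$, where $\partial_tw=-\alpha D_N^*(D_Nw+F)$ and $w_0=0$. Testing with $w$ shows that $\mathcal K$ has norm at most one on $L^2(Q)$.

We claim that $\mathcal K$ is bounded on $L^4(Q)$, uniformly in $N$ and $T$. Rescale space by $N$ and time by $\alpha N^2$. Up to sign, the entries of $\mathcal K$ are then sums of the operators
\[
 F\mapsto\int_0^t\nabla_i\nabla_j^*e^{(t-s)\Delta}F_s\,ds
\]
of the unit lattice. On $\R\times\Z^d$ their symbols are
\[
 M_{ij}(\tau,\omega)=\frac{(e^{\mathrm i\omega_i}-1)(e^{-\mathrm i\omega_j}-1)}{\mathrm i\tau+\sum_l|e^{\mathrm i\omega_l}-1|^2},\qquad(\tau,\omega)\in\R\times[-\pi,\pi]^d .
\]
The modulus of the denominator is comparable to $|\tau|+|\omega|^2$. Hence $\tau^n\omega^\gamma\partial_\tau^n\partial_\omega^\gamma M_{ij}$ is bounded for every $n$ and every multi-index $\gamma$. By the Marcinkiewicz multiplier theorem and transference (cf.\ \cite{Gr}), these operators are bounded on $L^4(\R\times\Z^d)$. On a finite time interval their kernels are integrable. Applying the bound to a periodic function cut off to a large box, and letting the box grow, gives the same bound on every discrete torus. This proves the claim.

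By the Riesz--Thorin theorem there is an $r>2$ such that $\vartheta\|\mathcal K\|_{L^r\to L^r}\le(1+\vartheta)/2$ for all $N$ and $T$. The solution $v$ in Lemma \ref{lem:apriori}(ii) satisfies
\[
 D_Nv=\mathcal K\big((a/\alpha-\mathrm{Id})D_Nv+F/\alpha\big).
\]
Since $v$ is a continuous path in a finite-dimensional space, $\|D_Nv\|_{L^r(Q)}$ is finite. The first term can therefore be absorbed, which proves the estimate.

\end{document}
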